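\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,booktabs}
\usepackage{hyperref}

\newtheorem{theoremintro}{Theorem}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\newtheorem{questionintro}[theoremintro]{Question}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
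\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\tP}{\widetilde{\mathrm{PSL}}_2(\bR)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator*{\colim}{colim}

\title{Calabi--Yau categories with hyperbolic fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Beauville--Bogomolov decomposition theorem fails for smooth and proper Calabi--Yau categories, along with its coarsest consequences.
In every dimension $d\geq 4$ we construct a connected $d$-Calabi--Yau category that has an \'etale cover for each finite cover of a closed hyperbolic surface.
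A cover of genus $g$ has irregularity $2g$ and nonzero Euler characteristic, so the categorical forms of the theorems of Bochner and of Cheeger--Gromoll are false.
The construction cancels the Euler class of the surface against the shift functor of an auxiliary category, in which the shift has small stable commutator length.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A projective manifold with trivial canonical bundle is, up to a finite cover, a torus times a simply connected manifold.
We ask whether Calabi--Yau categories obey a similar structure theorem, and find that from dimension four on they do not.

\subsection*{The decomposition theorem and categories}

\paragraph{Calabi--Yau manifolds}
Let $X$ be a connected complex projective manifold of dimension $d$ with trivial canonical bundle.
By the theorem of Beauville and Bogomolov \cite{Bea,Bog}, some finite \'etale cover of $X$ is the product of an abelian variety with simply connected Calabi--Yau and hyperk\"ahler manifolds.
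Three consequences go back to Bochner, Calabi, and Cheeger--Gromoll \cite{CG}:
\begin{itemize}
\item[(B)] $b_1(X)\leq 2d$.
\item[(C)] If $b_1(X)>0$, then the Euler characteristic of $X$ vanishes.
\item[(CG)] The Galois groups of connected finite \'etale covers of $X$ have abelian subgroups of bounded index.
\end{itemize}

\paragraph{Calabi--Yau categories}
A $\bZ$-graded dg category $\cX$ over $\bC$ is \emph{$d$-Calabi--Yau} if it is smooth and proper and its Serre functor is the shift $[d]$.
It is \emph{connected} if $\HH^{<0}(\cX)=0$ and $\HH^0(\cX)=\bC$.
Its \emph{irregularity} and \emph{Euler characteristic} are
\[
q(\cX)\coloneqq\dim\HH^1(\cX),\qquad
\chi(\cX)\coloneqq\sum_i(-1)^i\dim\HH_i(\cX).
\]
An action of a finite group $G$ on a category $\cY$ is \emph{free} if the twisted Hochschild homology $\HH_*(\cY,h)$ vanishes for every $h\neq1$ in $G$.
We then call $\cY$ an \emph{\'etale $G$-cover} of the equivariant category $\cY^G$.

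For $\cX=\Perf X$ we have $q(\cX)=b_1(X)$, and $\chi(\cX)$ is the topological Euler characteristic.
A finite group of automorphisms acts freely on $\Perf X$ exactly when it acts freely on $X$.
So all the statements above make sense for categories.

\begin{questionintro}\label{q:main}
Is there a decomposition theorem for connected Calabi--Yau categories?
Do they at least satisfy \textup{(B)}, \textup{(C)}, or \textup{(CG)}?
\end{questionintro}

\noindent Each part has a negative answer, and (B) cannot be repaired by any other function of $d$.

\begin{theoremintro}[Hyperbolic towers of Calabi--Yau categories]\label{thm:main}
Let $d\geq4$.
There exist a closed oriented hyperbolic surface $\Sigma$, an integer $c_d\neq0$, and for every connected finite cover $\Sigma'\to\Sigma$ a connected $d$-Calabi--Yau category $\cX(\Sigma')$, with the following properties.
Let $g$ be the genus of $\Sigma'$.
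\begin{enumerate}
\item We have $q(\cX(\Sigma'))=2g$ and $\chi(\cX(\Sigma'))=c_d\cdot(g-1)$.
\item The group $\Aut(\cX(\Sigma'))$ contains $(\bC^\times)^{2g}$.
\item If $\Sigma''\to\Sigma'$ is a connected Galois cover with finite group $G$, then $\cX(\Sigma'')$ is an \'etale $G$-cover of $\cX(\Sigma')$.
\end{enumerate}
For $d=4$ one can take $c_4=144$.
\end{theoremintro}

\noindent The next statement does not depend on how one defines the factors in a decomposition theorem.
It only presumes that a factor of torus type has $\chi=0$ and that a simply connected factor has $q=0$.

\begin{corollaryintro}\label{cor:main}
Let $d\geq4$.
\begin{enumerate}
\item No \'etale $G$-cover of $\cX(\Sigma')$ by a $d$-Calabi--Yau category is a tensor product of connected Calabi--Yau categories that each satisfy $\chi=0$ or $q=0$.
\item Every finite group acts freely on a connected $d$-Calabi--Yau category, with $d$-Calabi--Yau quotient.
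\end{enumerate}
\end{corollaryintro}

\noindent Both results are proved in \S\ref{ssec:proofs}.

\paragraph{Surface groups acting on categories}
Let $\Gamma\subset\PSL_2(\bR)$ be the fundamental group of a closed hyperbolic surface of genus $g$.
Its preimage $\tG$ in the universal cover $\tP$ has the presentation
\begin{equation}\label{eq:presentation}
\tG=\Big\langle a_1,b_1,\dots,a_g,b_g,z\ \Big|\ z\text{ central},\ \prod_{i=1}^g[a_i,b_i]=z^{2g-2}\Big\rangle .
\end{equation}
This group acts on a category $\cA$ whose objects are the geodesics of the hyperbolic plane, and $z$ acts as the shift $[2]$.
To pass to a $\bZ$-graded quotient by $\Gamma$, we tensor $\cA$ with a category on which $z$ acts as $[-2]$.

\begin{theoremintro}[Calabi--Yau categories from surface groups]\label{thm:construction}
Let $\cT$ be a connected $n$-Calabi--Yau category.
Let $\Phi\colon\tG\to\Aut(\cT)$ be a homomorphism such that
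\begin{itemize}
\item[\textup{(a)}] $\Phi(z)=[-2]$,
\item[\textup{(b)}] $\tG$ acts trivially on the line $\HH_n(\cT)$, and
\item[\textup{(c)}] $\Phi$ is not injective.
\end{itemize}
Then there is a connected $(n+1)$-Calabi--Yau category $\cX_\Gamma$ and a spectral sequence
\[
H_p\big(\Gamma,\HH_j(\cT)\big)\Longrightarrow\HH_{p+j-1}(\cX_\Gamma).
\]
The group $\Hom(\Gamma,\bC^\times)$ embeds in $\Aut(\cX_\Gamma)$.
If $\Gamma'\subset\Gamma$ is normal of finite index, then $\cX_{\Gamma'}$ is an \'etale $\Gamma/\Gamma'$-cover of $\cX_\Gamma$.
\end{theoremintro}

\noindent The proof occupies \S\ref{sec:circle} and \S\ref{sec:construction}.
Condition (c) is what supplies compact objects.
An element of $\ker\Phi$ with Poincar\'e translation number zero defines a closed geodesic that can carry any object of $\cT$, and such geodesics turn out to be dense.

\subsection*{Examples}

By \eqref{eq:presentation}, conditions (a) and (c) can be met as soon as the shift $[4g-4]$ is a product of $g-1$ commutators.
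This happens for some $g$ if the stable commutator length of $[1]$ is less than $\frac14$; see \cite{Cal} for this notion.

\begin{theoremintro}[Commutator length of the shift]\label{thm:scl}
Let $E$ be an elliptic curve and $n\geq3$.
For every $m\geq1$ the shift $[2nm]$ is a product of $m+2n+1$ commutators in $\Aut(\Perf E^n)$.
In particular, the stable commutator length of $[1]$ is at most $\frac1{2n}$.
\end{theoremintro}

\noindent This is proved in \S\ref{ssec:commutators}.
The four-dimensional examples in Theorem~\ref{thm:main} take for $\cT$ the category of the rigid Calabi--Yau orbifold $[E^3/\mu_3]$.

\subsection*{Further remarks}

\paragraph{Earlier work on Calabi--Yau categories}
Kuznetsov \cite{Kuz} constructed many Calabi--Yau categories inside derived categories of Fano varieties and began the study of their general properties.
Hyperk\"ahler categories, the counterpart of one type of factor in the decomposition theorem, are studied by Abuaf and Menet \cite{AM}; see also the survey \cite{BMS}.
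Huybrechts and Nieper-Wisskirchen \cite{HN} examined how the factors behave under derived equivalences of manifolds.
We have not found Question~\ref{q:main} recorded as a conjecture, and the formulation above is ours.
In symplectic geometry, Fine and Panov \cite{FP} showed that $c_1=0$ places no restriction on the fundamental group.
Their theorem does not provide smooth and proper categories.

\paragraph{Fukaya categories of surfaces}
One can think of $\cX_\Gamma$ as a Fukaya category of $\Sigma$ with coefficients in $\cT$, although we use no symplectic geometry.
The ordinary Fukaya category of a closed hyperbolic surface is described in \cite{Sei,Efi12,PS}.
It is not $\bZ$-graded, because the surface has no line field.
Mamaev \cite{Mam} allows dg categories as coefficients, on surfaces that have a Liouville form and a line field.
In our setting the coefficients make up for the missing line field.

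\paragraph{Sources of the methods}
The category $\cA$ is a graded form of the continuous cluster category of Igusa and Todorov \cite{IT}, and of the matrix factorization categories of Dyckerhoff and Kapranov \cite{DK}.
The identification of a full rotation with $[2]$ is treated in \cite{DK,Lur}.
Replacing weak inequalities by strict ones, as we do in \S\ref{ssec:theta}, is the basic device of almost mathematics \cite{GR}, and is familiar from the theory of dualizable categories \cite{Efi24}.
Smoothness is proved by a finite domination argument in the manner of Wall \cite{Wal}.

\paragraph{What is not proved}
We say nothing about dimensions $d\leq3$.
For $n=2$ the value $\frac1{2n}$ equals the threshold $\frac14$, so our estimate does not reach dimension three.
We also do not claim that the categories $\cX(\Sigma')$ embed in derived categories of varieties.

\begin{questionintro}
Is the irregularity of connected, smooth and proper $3$-Calabi--Yau categories bounded?
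\end{questionintro}

\paragraph{Analogies}
The following dictionary may help in reading the proofs.

\medskip
\begin{center}
\begin{tabular}{p{0.44\textwidth}p{0.44\textwidth}}
\toprule
\textbf{Fibration over $\Sigma$} & \textbf{The category $\cX_\Gamma$}\\
\midrule
hyperbolic plane & image of $\Theta$ in $D(\cA)$\\
fiber and monodromy & $\cT$ and $\Phi$\\
$c_1=0$ on the total space & $\Phi(z)=[-2]$\\
graded closed curve with trivial monodromy & element of $\ker\Phi$ of translation number zero\\
Leray spectral sequence & $H_*(\Gamma,\HH_*\cT)\Rightarrow\HH_*\cX_\Gamma$\\
\bottomrule
\end{tabular}
\end{center}
\medskip

\paragraph{Conventions}
A category is a small $\bZ$-graded dg category over $\bC$, considered up to Morita equivalence.
All operations are derived and all group actions are homotopy coherent.
We write $D(\cC)$ for the derived category of right modules, and $\End(\cC)$ for the category of bimodules, that is, of colimit-preserving endofunctors of $D(\cC)$.
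The group $\Aut(\cC)$ consists of isomorphism classes of invertible bimodules.
The symbol $\Hom$ denotes a complex and $\Hom^i$ its cohomology.
The Hochschild complex of $F\in\End(\cC)$ is $\Tr(F)$.

We call $\cC$ \emph{smooth} if $\Id$ is compact in $\End(\cC)$; a smooth category has a split generator.
We call $\cC$ \emph{proper} if its $\Hom$ complexes are perfect.
In that case $S_\cC\in\End(\cC)$ is defined by $\Hom(Y,S_\cC X)=\Hom(X,Y)^\vee$ for $X,Y\in\cC$.
If $\cC$ is $n$-Calabi--Yau, then $\HH^i(\cC)\cong\HH_{n-i}(\cC)$, and canonically $\HH_n(\cC)=\Hom^0(\Id[n],S_\cC)$.
The facts about group actions that we need are collected in Appendix~\ref{app:actions}.

\section{The category of the circle}\label{sec:circle}

\paragraph{Outline of section}
We define the category $\cA$ and an idempotent functor $\Theta$ on $D(\cA)$.
We then prove three statements about the action of a surface group.
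They will yield, in turn, the generation, the properness, and the smoothness of $\cX_\Gamma$.

\subsection{The definition}

\subsubsection{Setup}
Identify the boundary of the hyperbolic plane $\bH$ with $\bR/\bZ$.
The group $\tP$ acts on $\bR$ by increasing homeomorphisms, and its center is generated by $z\colon x\mapsto x+1$.
Call an element \emph{balanced} if its image in $\PSL_2(\bR)$ is hyperbolic and it has a fixed point in $\bR$.
A balanced element has one attracting and one repelling fixed point modulo $\bZ$.
Every element with hyperbolic image is $z^m$ times a balanced one, where $m\in\bZ$ is its translation number.
Throughout, $\Gamma\subset\PSL_2(\bR)$ is a torsion-free cocompact lattice and $\tG$ is its preimage.

\begin{definition}\label{def:A}
An object of $\cA$ is a nondecreasing real sequence $X=(x_i)_{i\in\bZ}$ with $x_{i+2}=x_i+1$.
A morphism $X\to Y$ of degree $m$ is a $2$-periodic sequence $(f_i)$ of complex numbers such that $f_i=0$ unless $x_i\leq y_{i+m}$.
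The differential and the composition are
\begin{equation}\label{eq:dg}
(df)_i=f_i-(-1)^mf_{i+1},\qquad (f'f)_i=f'_{i+m}f_i .
\end{equation}
For $a\leq b\leq a+1$, let $L_{a,b}$ be the object with $x_0=a$ and $x_1=b$.
\end{definition}

The objects are the graded matrix factorizations of rank one of the arrow $x\to x+1$ in the ordered set $\bR$.
One should picture $L_{a,b}$ as the geodesic with endpoints $a$ and $b$.
Any nondecreasing map $\bR\to\bR$ that commutes with $z$ defines a dg functor on $\cA$.
In particular $\tP$ acts strictly.
If $a\leq c$ and $b\leq d$, the constant sequence $1$ is a closed morphism $L_{a,b}\to L_{c,d}$, which we call \emph{canonical}.

\begin{lemma}\label{lem:basic}
\leavevmode
\begin{enumerate}
\item We have $L_{a,b}[1]\cong L_{b,a+1}$, and $z\cong[2]$ as functors.
\item The space $\Hom^0(L_{a,b},L_{c,d})$ is the line spanned by the canonical morphism if $a\leq c<b\leq d<a+1$, and is zero otherwise.
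\item Let $w\in\bR$ and let $J$ be the ordered set $(w,w+1)$.
The functor $x\mapsto P_x\coloneqq L_{w,x}$ is a Morita equivalence from the linearization $\bC J$ to $\cA$.
It is equivariant for the stabilizer of $w$.
\end{enumerate}
In particular $\cA$ is proper and connected.
\end{lemma}

\begin{proof}
The isomorphisms in (i) are given by the sequences $(-1)^i$ and $1$.
For (ii), a cycle of degree zero is a constant sequence, and it can be nonzero exactly when $a\leq c$ and $b\leq d$.
It is a boundary exactly when there is a nonzero morphism of degree $-1$, that is, when $b\leq c$ or $a+1\leq d$.

By (i) and (ii), the complex $\Hom(P_y,P_x)$ is $\bC$ for $y\leq x$ and is acyclic otherwise.
Every nonzero object of $\cA$ is a shift of some $L_{a,b}$ with $w\leq a<b<w+1$.
This is the cone of the canonical morphism $L_{w,a}\to L_{w,b}$, as one sees by cancelling the identity component at $w$ in the matrix factorization of the cone.
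This proves (iii).
Connectedness follows from Lemma~\ref{lem:poset}.
\end{proof}

\subsection{The functor \texorpdfstring{$\Theta$}{Theta}}\label{ssec:theta}

\subsubsection{Setup}
Let $\Theta\subset\Id$ be the sub-bimodule obtained by imposing the strict inequality $x_i<y_{i+m}$ in Definition~\ref{def:A}.
It is $\tP$-equivariant, and
\begin{equation}\label{eq:theta}
\Theta L_{a,b}=\colim_{\varepsilon\downarrow0}L_{a-\varepsilon,b-\varepsilon}.
\end{equation}
By cofinality both maps $\Theta\Theta\to\Theta$ are isomorphisms.
Hence $\Theta$ is a colocalization: $\Hom(\Theta M,\Theta M')=\Hom(\Theta M,M')$ for all $M,M'\in D(\cA)$.

Given a condition $(*)$ on $(y,x)\in J^{\mathrm{op}}\times J$, we write $\one_{(*)}$ for the $\bC J$-bimodule that equals $\bC$ where $(*)$ holds and vanishes elsewhere, with identity maps between the nonzero values.

\begin{proposition}\label{prop:theta}
\leavevmode
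\begin{enumerate}
\item In the model of Lemma~\ref{lem:basic}(iii) we have $\Theta[1]\cong\one_{x\leq y}\cong S_\cA$.
\item We have $\Tr(\Theta)\cong\bC[-1]$.
If $h\in\tP$ has hyperbolic image, then $\Tr(h\Theta)=0$.
\item The group $\tP$ acts trivially on the lines $\Hom^0(\Theta[1],S_\cA)$ and $H^1\Tr(\Theta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\Hom(P_y,\Theta P_x[1])=\colim_\varepsilon\Hom(L_{w,y},L_{x-\varepsilon,w+1-\varepsilon})$.
By Lemma~\ref{lem:basic} this is spanned by the canonical morphism in degree zero if $x\leq y$, and is acyclic otherwise.
The bimodule $\Hom(P_x,P_y)^\vee$ has the same description, which proves (i).

For (ii), we may assume that $h=1$ or that $h$ is balanced, since $z\cong[2]$.
Choose $w$ fixed by $h$.
By (i), the bimodule $h\Theta[1]$ is the cokernel of the inclusion of $\one_{y<hx}$ in the constant bimodule.
The Hochschild complex of the constant bimodule is the chain complex of the nerve of $J$, which is contractible.
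The Hochschild complex of $\one_{y<hx}$ is the subcomplex spanned by the chains
\[
x_0\leq\dots\leq x_m<hx_0 .
\]
For $h=1$ there are no such chains, so $\Tr(\Theta)[1]\cong\bC$.
For balanced $h$ they all lie in the nonempty open interval $\{x\in J\colon x<hx\}$, on which $h$ is conjugate to the unit translation of $\bR$.
They therefore form the nerve of the cover of $\bR$ by all open intervals of length one, which is contractible.
So the inclusion is a quasi-isomorphism on Hochschild complexes.

For any proper category $\cC$, linear duality gives
\begin{equation}\label{eq:endS}
\Hom^*(S_\cC,S_\cC)\cong\HH^*(\cC).
\end{equation}
Hence both spaces in (iii) are lines.
The action on them is trivial because $\tP$ is a perfect group.
\end{proof}

\subsection{Strict morphisms}

\begin{definition}
A canonical morphism $L_{a,b}\to L_{a',b'}$ is \emph{strict} if $a<a'<b<b'<a+1$.
\end{definition}

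A shift of a strict morphism is strict, up to sign.
For $a<b<a+1$, the colimit \eqref{eq:theta} can be taken along a sequence of strict morphisms.
The next result factors a strict morphism through the axis of a balanced element.

\begin{proposition}\label{prop:factor}
Let $s\colon L_{a,b}\to L_{a',b'}$ be strict.
Let $\gamma$ be balanced, with a repelling fixed point $p\in(a,a')$ and an attracting fixed point $r\in(b,b')$.
\begin{enumerate}
\item The object $\Theta L_{p,r}$ is compact in $D(\cA)^{\langle\gamma\rangle}$.
\item After replacing $\gamma$ by a positive power, the morphism $\Ind s$ of $D(\cA)^{\langle\gamma\rangle}$ factors through $\Theta L_{p,r}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Take $w=p$ in Lemma~\ref{lem:basic}(iii), and write $\bC_I$ for the constant module supported on an interval $I\subset J$.
Thus $P_x=\bC_{(p,x]}$.
By Proposition~\ref{prop:theta}(i),
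\[
\Theta L_{p,r}[1]\cong\bC_{[r,p+1)}=\bC_{(p,p+1)}/\bC_{(p,r)} .
\]
The equivariant structure on this module is unique up to a scalar, and the scalar does not affect compactness.
Pick $x\in(p,r)$.
The points $\gamma^jx$ increase to $r$, so we have an equivariant telescope resolution
\[
0\to\bigoplus_{j\in\bZ}P_{\gamma^jx}\to\bigoplus_{j\in\bZ}P_{\gamma^jx}\to\bC_{(p,r)}\to0 .
\]
Its first two terms are $\Ind P_x$, so $\bC_{(p,r)}$ is compact.
The same argument applies to $\bC_{(p,p+1)}$, using a point $x\in(r,p+1)$, for which the $\gamma^{-j}x$ increase to $p+1$.

(ii) Put $L'=L_{a',b'}$.
Modulo $\bZ$, both endpoints of $\gamma^jL'$ tend to $r$ as $j\to+\infty$, and both tend to $p$ as $j\to-\infty$.
By Lemma~\ref{lem:basic}, whenever $c<p<d<r<c+1$ we get
\begin{equation}\label{eq:far}
\Hom^*(L_{c,d},\gamma^jL')=0\quad\text{for }|j|\gg0 .
\end{equation}
This applies to $L_{a,b}$.
After passing to a power of $\gamma$, we may assume that $\Hom^*(L_{a,b},\gamma^jL')=0$ for all $j\neq0$.

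Let $Q$ be the cone of $\Ind L'=\bigoplus_j\gamma^jL'\to\prod_j\gamma^jL'$.
For small $\varepsilon>0$, \eqref{eq:far} gives $\Hom(L_{p-\varepsilon,r-\varepsilon},Q)=0$.
Hence $\Hom(\Theta L_{p,r},Q)=0$, and the same holds for equivariant morphisms.
By adjunction, the canonical morphism $\Theta L_{p,r}\to L'$ defines an equivariant morphism to $\prod_j\gamma^jL'$, which therefore lifts to $\Ind L'$.
Compose the lift with the morphism $\Ind L_{a,b}\to\Theta L_{p,r}$ adjoint to the canonical one.
The composite lies in $\bigoplus_j\Hom^0(L_{a,b},\gamma^jL')=\Hom^0(L_{a,b},L')$, and it equals $s$.
\end{proof}

\begin{proposition}\label{prop:finite}
Let $s\colon L_1\to L_2$ and $s'\colon L_3\to L_4$ be strict.
For all $h\in\tG$ outside finitely many cosets of $\langle z\rangle$, the map
\[
\Hom^*(L_2,hL_3)\to\Hom^*(L_1,hL_4),\qquad f\mapsto h(s')\circ f\circ s,
\]
is zero.
\end{proposition}

\begin{proof}
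Since $z\cong[2]$ and $s'$ can be replaced by $s'[1]$, it is enough to treat degree zero.
Write $L_i=L_{a_i,b_i}$ and suppose that the map is nonzero.
Lemma~\ref{lem:basic}(ii), applied to its source and its target, gives
\[
h[a_3,a_4]\subset[a_2,b_1]\quad\text{and}\quad h[b_3,b_4]\subset[b_2,a_1+1].
\]
The two arcs on the right are closed and disjoint in $\bR/\bZ$, and the two on the left are nondegenerate.
On the other hand, any sequence of distinct elements of the discrete group $\Gamma$ has a subsequence that converges to a constant map on the complement of one point of the circle.
So only finitely many elements of $\Gamma$ satisfy both inclusions.
\end{proof}

\subsection{Finite domination}

\begin{proposition}\label{prop:domination}
The bimodule $\Theta$ is compact in $\End(\cA)^{\tG}$, where $\tG$ acts by conjugation.
\end{proposition}

The idea is to write $\Theta$ as the homology of a family of half-planes.
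We need two preliminaries.

\subsubsection{Step functions}\label{sssec:step}
Let $\varphi\colon\bR\to\bR$ be nondecreasing and commute with $z$.
Call it a \emph{step function} if there are points $c_0<\dots<c_l<c_{l+1}=c_0+1$ such that $\varphi$ is constant on each $[c_j,c_{j+1})$.
Step functions are preserved by conjugation by $\tP$ and by finite minima.

The functor defined by a step function is compact in $\End(\cA)$.
To see this, take $w=c_0$ in Lemma~\ref{lem:basic}(iii) and consider the functors
\[
F_j\colon P_x\mapsto L_{\varphi(w),\,\varphi(\min(x,c_j))},\qquad 0\leq j\leq l .
\]
Then $F_0=0$ and $F_l=\varphi$.
The cone of $F_{j-1}\to F_j$ vanishes on $P_x$ for $x<c_j$, and is a fixed compact object $C_j$ for $x\geq c_j$.
So it is the compact bimodule $\Hom(P_{c_j},-)\otimes C_j$.

\subsubsection{Families of complexes}\label{sssec:families}
Let $N$ be a finite-dimensional simplicial complex with an action of $\Gamma$.
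A \emph{family} $K$ in $N$ is a collection of subcomplexes $K_{a,b}$, for $a,b\in\bR$, decreasing in $a$ and increasing in $b$, such that $K_{ha,hb}=hK_{a,b}$ for $h\in\tG$.
In particular $K_{a+1,b+1}=K_{a,b}$.
Define
\[
M_K(X,Y)\coloneqq\bigoplus_{m\in\bZ}\big\{\text{$2$-periodic sequences }(f_i)\colon f_i\in C_*(K_{x_i,y_{i+m}})\big\}[-m],
\]
where $C_*$ denotes oriented simplicial chains.
The formulas \eqref{eq:dg} and the simplicial boundary make $M_K$ a $\tG$-equivariant bimodule.
For example, $\Theta$ comes from the family that is a point for $a<b$ and is empty otherwise.

A map of families that is a homology isomorphism for every $(a,b)$ induces a quasi-isomorphism of bimodules.
Indeed, the filtration by $m$ is finite in each total degree.

\subsubsection{Proof of Proposition~\ref{prop:domination}}
For $0<b-a<1$, let $H_{a,b}\subset\bH$ be the open half-plane with ideal boundary arc $(a,b)$.
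Set $H_{a,b}=\bH$ if $b-a\geq1$ and $H_{a,b}=\emptyset$ if $b\leq a$.
Choose an open ball $B\subset\bH$ whose $\Gamma$-translates cover $\bH$, and let $N$ be the nerve of this cover.
Its simplices are the nonempty finite sets $\sigma\subset\Gamma$ for which $B_\sigma\coloneqq\bigcap_{h\in\sigma}hB$ is nonempty.
The group $\Gamma$ permutes them freely, with finitely many orbits.

Since $B$ is bounded, there is $\eta>0$ such that $b-a\geq\eta$ whenever $B$ meets $H_{a,b}$.
Choose a step function with $x-\eta\leq\varphi(x)<x$ for all $x$.
For a simplex $\sigma$ put $\varphi_\sigma\coloneqq\min_{h\in\sigma}h\varphi h^{-1}$; this does not depend on the lifts of the elements $h$ to $\tG$.
Define two families in $N$:
\[
K^-_{a,b}\coloneqq\{\sigma\colon B_\sigma\cap H_{a,b}\neq\emptyset\},\qquad
K^+_{a,b}\coloneqq\{\sigma\colon a\leq\varphi_\sigma(b)\}.
\]
The choice of $\varphi$ and equivariance give $K^-\subset K^+$, and both families are empty when $b\leq a$.
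Collapsing $N$ to a point, we obtain equivariant maps
\[
M_{K^-}\to M_{K^+}\to\Theta .
\]
For $a<b$ the complex $K^-_{a,b}$ is the nerve of a cover of the convex set $H_{a,b}$ by convex open sets, so it is contractible.
By \S\ref{sssec:families} the composite is a quasi-isomorphism.
Hence $\Theta$ is a retract of $M_{K^+}$.

The skeleta of $N$ give a finite filtration of $M_{K^+}$ with graded pieces $\bigoplus_{\dim\sigma=j}\varphi_\sigma[j]$.
Each piece is a finite sum of objects induced from $\langle z\rangle$ to $\tG$, one for each orbit of simplices.
These are compact by \S\ref{sssec:step} and \S\ref{sssec:equivariant}.
\hfill\qed

\section{Construction and properties of the category}\label{sec:construction}

\paragraph{Outline of section}
We prove Theorem~\ref{thm:construction}.
After defining $\cX_\Gamma$, we show that it has enough objects, that it is smooth, and that it is proper and Calabi--Yau.
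Its Hochschild homology is computed last.

\subsection{The definition}

\subsubsection{Setup}
Fix $\cT$ and $\Phi$ as in Theorem~\ref{thm:construction}, and a split generator $T$ of $\cT$.
Put $\cB\coloneqq\cA\otimes\cT$.
This category is proper, and it is connected by Lemma~\ref{lem:poset}.
Since $z$ acts as $[2]$ on $\cA$ and as $[-2]$ on $\cT$, the formula $h\mapsto h\otimes\Phi(h)$ defines a homomorphism $\Gamma\to\Aut(\cB)$.
By Lemma~\ref{lem:rigid}(i) it lifts to an action of $\Gamma$ on $\cB$.
We fix one lift, and use its restriction for all subgroups of $\Gamma$.

The functor $\Theta_\cB\coloneqq\Theta\otimes\Id$ is a colocalization of $D(\cB)$.
Its image is generated under colimits and shifts by the objects $\Theta L_{a,b}\otimes T$.
The image is $\Gamma$-invariant, so $\Theta_\cB$ is canonically $\Gamma$-equivariant.

Let $\cV$ be the category of compact objects of $D(\cB)^\Gamma$, so that $D(\cV)=D(\cB)^\Gamma$.
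Let $\Theta_\cV$ be the induced colocalization of $D(\cV)$, and let $\mathbf X\subset D(\cV)$ be its image.
For an object or a morphism $L$ of $D(\cA)$, write
\[
\overline L\coloneqq\Ind(L\otimes T)\in D(\cV).
\]
The objects $\overline{\Theta L_{a,b}}$ generate $\mathbf X$.

\begin{definition}
The category $\cX=\cX_\Gamma$ is $\mathbf X\cap\cV$.
\end{definition}

\subsection{Compact generation}

\begin{lemma}[Density of balanced elements in the kernel]\label{lem:dense}
Let $a<a'<b<b'<a+1$.
Then $\ker\Phi$ contains a balanced element with a repelling fixed point in $(a,a')$ and an attracting fixed point in $(b,b')$.
\end{lemma}

\begin{proof}
Take $1\neq\nu\in\ker\Phi$.
The shift has infinite order in $\Aut(\cT)$, so $\nu\notin\langle z\rangle$.
Hence $\nu=z^m\nu_0$ with $\nu_0$ balanced.
Choose an attracting fixed point $t^+$ and a repelling fixed point $t^-$ of $\nu_0$ with $t^+<t^-<t^++1$.
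The pairs of fixed points of elements of $\Gamma$ are dense among all pairs of points of the circle.
So $\tG$ can move the interval $[t^+,t^-]$ into any given open interval.

Choose nondegenerate closed intervals $U\subset(a,a')$ and $V\subset(b,b')$.
Let $\alpha$ and $\beta$ be the conjugates of $\nu_0$ by elements that move $[t^+,t^-]$ into the interior of $U$ and of $V$, respectively.
Then $\alpha$ moves every point outside $U+\bZ$ to the right, and $\beta$ does the same outside $V+\bZ$.
For large $j$ we therefore have
\begin{align*}
\alpha^j(V-1)&\subset\operatorname{int}U, & \beta^{-j}(U)&\subset V-1,\\
\alpha^{-j}(V)&\subset U, & \beta^j(U)&\subset V .
\end{align*}
Put $\gamma=\alpha^j\beta^{-j}$.
The central factors $z^{\pm mj}$ cancel, so $\gamma$ is the product of a conjugate of $\nu^j$ and a conjugate of $\nu^{-j}$.
Thus $\gamma\in\ker\Phi$.
Moreover $\gamma(U)\subset\operatorname{int}U$ and $\gamma^{-1}(V)\subset V$.
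So $\gamma\neq1$, and $\gamma$ has fixed points in $U$ and in $V$.
Either $\gamma$ or its inverse is the required element.
\end{proof}

\begin{theorem}\label{thm:generation}
We have $\mathbf X=D(\cX)$.
\end{theorem}

\begin{proof}
We first show that, for every strict morphism $s$, the morphism $\overline s$ factors through an object of $\cX$.
Choose $\gamma$ by Lemma~\ref{lem:dense}, and replace it by a power as in Proposition~\ref{prop:factor}.
An action of the free group $\langle\gamma\rangle$ is determined by the isomorphism class of its generator.
Since $\gamma\in\ker\Phi$, the action of $\langle\gamma\rangle$ on $\cB$ is the tensor product of its action on $\cA$ and the trivial action on $\cT$.
So we have functors
\[
D(\cA)^{\langle\gamma\rangle}\xrightarrow{\ -\otimes T\ }D(\cB)^{\langle\gamma\rangle}\xrightarrow{\ \Ind\ }D(\cB)^\Gamma ,
\]
both of which preserve compact objects.
They take $\Ind s$ to $\overline s$, and they take $\Theta L_{p,r}$ to an object of $\mathbf X$.
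The claim now follows from Proposition~\ref{prop:factor}.

Let $M\in\mathbf X$ satisfy $\Hom(\cX,M)=0$.
By the claim, every $\overline s$ induces zero on $\Hom^*(-,M)$.
The object $\overline{\Theta L_{a,b}}$ is the colimit of a sequence of such morphisms, so $\Hom(\overline{\Theta L_{a,b}},M)=0$.
These objects generate $\mathbf X$, so $M=0$.
\end{proof}

\subsection{Smoothness}

\begin{theorem}\label{thm:smooth}
The category $\cX$ is smooth.
\end{theorem}

\begin{proof}
The categories $\cT\otimes\cT^{\mathrm{op}}$ and $\cB\otimes\cB^{\mathrm{op}}$ are connected, by the K\"unneth formula and Lemma~\ref{lem:poset}.
By Lemma~\ref{lem:rigid}(ii), the homomorphism $\Phi$ defines a conjugation action of $\tG$ on the pair $(\End(\cT),\Id)$.
By the same lemma, its tensor product with the action on $(\End(\cA),\Id)$ agrees with the pullback of the conjugation action of $\Gamma$ on $(\End(\cB),\Id)$.
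So the functor
\[
\End(\cA)\to\End(\cB),\qquad F\mapsto F\otimes\Id,
\]
is $\tG$-equivariant.
It preserves compact objects because $\cT$ is smooth, and so does the induced functor on equivariant categories.

By Proposition~\ref{prop:domination}, the object $\Theta_\cB$ is therefore compact in $\End(\cB)^{\tG}$.
Its equivariant structure here is the canonical one, because the map $\Theta_\cB\to\Id$ is equivariant and a colocalization is unique up to contractible choice.
By Lemma~\ref{lem:gysin}, $\Theta_\cB$ is compact in $\End(\cB)^\Gamma$.
Hence $\Theta_\cV$ is compact in $\End(\cV)$, by \S\ref{sssec:bimodules}.

Finally, extension of bimodules along the full embedding $\cX\subset\cV$ is fully faithful and preserves colimits.
By Theorem~\ref{thm:generation} it takes $\Id_\cX$ to $\Theta_\cV$.
So $\Id_\cX$ is compact.
\end{proof}

\subsection{Properness and the Serre functor}

\begin{lemma}[Vanishing criterion]\label{lem:vanishing}
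Let $Q$ be a $\cV$-bimodule such that $Q(\overline s,\overline{s'})$ is zero on cohomology for all strict morphisms $s,s'$.
Then $Q(X,Y)=0$ for all $X,Y\in\cX$.
\end{lemma}

\begin{proof}
View $Q$ as an endofunctor of $D(\cV)$.
For $L,L'\in\cA$, write $L_\varepsilon$ and $L'_\delta$ for the terms of the colimits \eqref{eq:theta}.
Then
\[
\Hom\big(\overline{\Theta L},Q\,\overline{\Theta L'}\big)=\lim_\varepsilon\colim_\delta Q\big(\overline{L_\varepsilon},\overline{L'_\delta}\big).
\]
By assumption, the transition maps of the inverse system are zero on cohomology, so the limit vanishes.
It follows that $\Theta_\cV Q$ kills the generators $\overline{\Theta L'}$, and hence all of $\mathbf X$.
For $X,Y\in\cX$ we conclude that $Q(X,Y)=\Hom(X,\Theta_\cV QY)=0$.
\end{proof}

\begin{theorem}\label{thm:cy}
The category $\cX$ is proper and $S_\cX\cong[n+1]$.
\end{theorem}

\begin{proof}
For $L,L'\in\cA$ we have, choosing a lift of each $h$ to $\tG$,
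\begin{equation}\label{eq:sum}
\Hom(\overline L,\overline{L'})=\bigoplus_{h\in\Gamma}\Hom(L,hL')\otimes\Hom(T,\Phi(h)T).
\end{equation}
Each summand is perfect.
Composition with a pair $(\overline s,\overline{s'})$ respects the decomposition.
By Proposition~\ref{prop:finite}, it is zero on the cohomology of all but finitely many summands.

Consider the exact functor on complexes
\[
c(W)\coloneqq\Cone\big(W[u^{\pm1}]\to W[u^{\pm1}]^{\vee\vee}\big),\qquad\deg u=2 .
\]
We have $c(W)=0$ exactly when $W$ is perfect.
A map of finite rank on total cohomology factors through a perfect complex, so $c$ kills it.
Lemma~\ref{lem:vanishing}, applied to the bimodule $c\circ\Hom$, shows that $\cX$ is proper.

Next, Proposition~\ref{prop:theta}(i) gives an isomorphism
\[
\Theta_\cB[n+1]\cong S_\cA\otimes S_\cT=S_\cB .
\]
By \eqref{eq:endS}, the complex $\Hom(\Theta_\cB[n+1],S_\cB)$ has no negative cohomology, and its $H^0$ is the line $\Hom^0(\Theta[1],S_\cA)\otimes\HH_n(\cT)$.
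The group $\Gamma$ acts trivially on this line, by Proposition~\ref{prop:theta}(iii) and condition (b).
So the isomorphism can be made $\Gamma$-equivariant.

By \S\ref{sssec:bimodules}, we obtain a map of $\cV$-bimodules $\Theta_\cV[n+1]\to\Id_\cV^\vee$ to the linear dual of the diagonal.
On a pair of objects $\overline{L'},\overline L$, it is the natural map from the direct sum to the product of the duals of the summands in \eqref{eq:sum}.
Its cone satisfies the hypothesis of Lemma~\ref{lem:vanishing}, because only finitely many summands survive composition with a pair of strict morphisms.
So the map is an isomorphism on $\cX$, where $\Theta_\cV$ restricts to the diagonal bimodule.
\end{proof}

\subsection{Hochschild homology}

\subsubsection{End of the proof of Theorem~\ref{thm:construction}}\label{sssec:hh}
By Theorems~\ref{thm:smooth} and~\ref{thm:cy}, the category $\cX$ is $(n+1)$-Calabi--Yau.
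The functor $\Theta_\cV$ is the composite of the projection to $D(\cX)$ with the inclusion.
Cyclicity of the trace and \eqref{eq:trace} therefore give
\[
\Tr(\Id_\cX)=\Tr(\Theta_\cV)=C_*\Big(\Gamma,\ \bigoplus_{h\in\Gamma}\Tr(h\Theta)\otimes\Tr(\Phi(h))\Big).
\]
Every $h\neq1$ is hyperbolic, so by Proposition~\ref{prop:theta}(ii) only the term $h=1$ survives.
Its homology is $\HH_*(\cT)$, lowered in degree by one, and by Proposition~\ref{prop:theta}(iii) the group $\Gamma$ acts on it through $\Phi$.
This gives the spectral sequence.

Since $\cT$ is connected, $\HH_j(\cT)$ vanishes for $j>n$ and is a line for $j=n$.
By condition (b) we find $\HH_{>n+1}(\cX)=0$ and $\HH_{n+1}(\cX)=H_2(\Gamma,\bC)=\bC$.
Thus $\cX$ is connected.

Characters $\psi\colon\Gamma\to\bC^\times$ act on $D(\cB)^\Gamma$ by tensor product, and they preserve $\cX$.
The same computation, with coefficients twisted by $\psi$, gives $\HH_{n+1}(\cX,\psi)=H_2(\Gamma,\psi)$.
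This vanishes for $\psi\neq1$, so such a character is not isomorphic to the identity functor.

Finally, let $\Gamma'\subset\Gamma$ be normal of finite index.
Conditions (a) and (b) pass to $\Gamma'$, and so does (c), since $\tG$ is torsion-free.
Taking invariants in two steps gives $\cX_\Gamma=(\cX_{\Gamma'})^{\Gamma/\Gamma'}$.
By \eqref{eq:trace}, the Hochschild homology of $\cX_{\Gamma'}$ twisted by a nontrivial coset involves only terms with $h\neq1$.
So it vanishes, and the action is free.
\hfill\qed

\section{Examples}

\paragraph{Outline of section}
We write large shifts on a power of an elliptic curve as short products of commutators.
We then pass to finite quotients, which have no $\HH^1$, and deduce the results stated in the introduction.

\subsection{The shift as a product of commutators}\label{ssec:commutators}

\subsubsection{Setup}
Let $E$ be an elliptic curve with origin $o$.
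By Seidel--Thomas \cite[\S3d]{ST}, the braid group $B_3=\langle\sigma_1,\sigma_2\rangle$ maps to $\Aut(\Perf E)$, with $\sigma_1$ acting as $-\otimes\cO(o)$, with $\sigma_2$ acting as the spherical twist along $\cO$, and with $(\sigma_1\sigma_2)^6$ acting as $[2]$.
We let $B_3$ act on $\Perf E^n$ by $n$-th external powers, so that $(\sigma_1\sigma_2)^6$ acts as $[2n]$.

A primitive vector $\ell\in\bZ^n$ defines a homomorphism $\ell\colon E^n\to E$.
Let $D_\ell$ be the functor $-\otimes\ell^*\cO(o)$.
Then $\sigma_1$ acts as $D_{e_1}\cdots D_{e_n}$, where $e_1,\dots,e_n$ is the standard basis.
Let $H\subset\Aut(\Perf E^n)$ be the group generated by $[1]$, the image of $B_3$, the $D_\ell$, and $\SL_n(\bZ)$.

\begin{proposition}\label{prop:commutators}
Let $n\geq3$ and $m\geq1$.
Then $[2nm]$ is a product of $m+2n+1$ commutators in $H$, and the abelianization of $H$ is finite.
\end{proposition}

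\begin{proof}
In $B_3$ we have the identity
\begin{equation}\label{eq:braid}
\kappa\coloneqq[\sigma_1\sigma_2^{-1},\sigma_1^{-1}\sigma_2]=\sigma_1^6(\sigma_1\sigma_2)^{-3}.
\end{equation}
To check it, map $B_3$ to $\SL_2(\bZ)$ by $\sigma_1\mapsto\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\sigma_2\mapsto\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$.
Both sides go to $-\left(\begin{smallmatrix}1&6\\0&1\end{smallmatrix}\right)$.
Both have exponent sum zero, while the kernel of this map is generated by $(\sigma_1\sigma_2)^6$, of exponent sum $12$.

Raising \eqref{eq:braid} to the power $2m$, we get in $H$
\[
[2nm]=\kappa^{-2m}\cdot D_{e_1}^{12m}\cdots D_{e_n}^{12m}.
\]
By Culler's identity \cite{Cul}, the $j$-th power of a commutator is a product of $\lfloor j/2\rfloor+1$ commutators.
So $\kappa^{-2m}$ is a product of $m+1$ commutators.

Since $\cO(o)$ is symmetric, the theorem of the cube gives $D_{e_i+e_j}D_{e_i-e_j}=D_{e_i}^2D_{e_j}^2$ for $i\neq j$.
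Hence for every $t\in\bZ$,
\[
D_{e_i}^{2t}=\big(D_{e_i+e_j}^tD_{e_j}^{-t}\big)\big(D_{e_i-e_j}^tD_{e_j}^{-t}\big).
\]
All the $D_\ell$ are conjugate under $\SL_n(\bZ)$, so each bracket is one commutator.
This proves the first claim.

In the abelianization of $H$, the $D_\ell$ have a common image of order at most two.
The conjugate elements $\sigma_1$ and $\sigma_2$ map to a power of it, and $[1]$ has order dividing $2n$.
The group $\SL_n(\bZ)$ is perfect.
This proves the second claim.
\end{proof}

\noindent Theorem~\ref{thm:scl} follows.

\subsection{Orbifold coefficients}

\subsubsection{Setup}\label{sssec:orbifold}
Let $(n,k)$ be $(3,3)$ or $(4,2)$, and let $E$ be an elliptic curve on which $\mu_k$ acts faithfully by group automorphisms.
The diagonal action on $E^n$ preserves the volume form, so
\[
\cT_n\coloneqq\Perf[E^n/\mu_k]
\]
is $n$-Calabi--Yau.
By the orbifold Hochschild--Kostant--Rosenberg theorem \cite{ACH}, its Hochschild homology is the invariant part of the sum, over $h\in\mu_k$, of the Hochschild homologies of the fixed loci.
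The identity contributes $\bigoplus_{p-q=j}H^{p,q}(E^n)$ to $\HH_j$ when $k$ divides $j$, and nothing otherwise.
Each of the other elements has isolated fixed points, $27$ for $n=3$ and $256$ for $n=4$, and they contribute to $\HH_0$.
So $\cT_n$ is connected, $q(\cT_n)=0$, and
\[
\chi(\cT_3)=(20-2)+2\cdot27=72,\qquad\chi(\cT_4)=128+256=384 .
\]

For $n\geq5$ put $\cT_n\coloneqq\cT_3\otimes\Perf Y$, where $Y\subset\mathbb P^{n-2}$ is a smooth hypersurface of degree $e=n-1$.
It has trivial canonical bundle and $b_1=0$, and its Euler characteristic $e+\big((1-e)^e-1\big)/e$ is nonzero since $e\geq4$.
Thus for every $n\geq3$ we have a connected $n$-Calabi--Yau category $\cT_n$ with $q=0$ and $\chi\neq0$.

\begin{proposition}\label{prop:phi}
For every $n\geq3$ there exist a closed hyperbolic surface group $\Gamma$ and a homomorphism $\Phi\colon\tG\to\Aut(\cT_n)$ satisfying \textup{(a)}, \textup{(b)} and \textup{(c)}.
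\end{proposition}

\begin{proof}
For $n\geq5$ we can act on the factor $\cT_3$ alone, so assume $n\in\{3,4\}$.
The generators of $H$ commute with $\mu_k$.
So the Fourier--Mukai kernel of any element of $H$ is invariant under the diagonal action of $\mu_k$.
Since $\mu_k$ is cyclic, each such kernel admits a linearization, unique up to a character, and a linearized kernel defines an autoequivalence of $\cT_n$ \cite{Plo}.
The linearized kernels thus form a central extension $\widehat H$ of $H$ by a group of order $k$, with a homomorphism $\widehat H\to\Aut(\cT_n)$.
The abelianization of $\widehat H$ is finite.

Take $m=14$ in Proposition~\ref{prop:commutators}, lift the relation to $\widehat H$, and raise it to the power $k$ to remove the central error.
We find that $[28nk]$ is a product of $k(2n+15)$ commutators in $\widehat H$.
Put $g=7nk+1$.
Then $28nk=4g-4$, and $k(2n+15)\leq g-1$ because $n\geq3$.
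Hence $[-2]^{2g-2}$ is a product of $g-1$ commutators.
By \eqref{eq:presentation} there is a homomorphism $\tG\to\widehat H$ with $z\mapsto[-2]$ and $a_g,b_g\mapsto1$.
It satisfies (a) and (c).

The character by which $\widehat H$ acts on the line $\HH_n(\cT_n)$ has finite image, and it is trivial on $[2]$.
So (b) holds after replacing $\Gamma$ by a subgroup of finite index.
This does not affect (a) or (c).
\end{proof}

\subsection{Proofs of the main results}\label{ssec:proofs}

\subsubsection{Proof of Theorem~\ref{thm:main}}
Put $n=d-1$.
Take $\Gamma$ and $\Phi$ from Proposition~\ref{prop:phi}, and let $\Sigma=\Gamma\backslash\bH$.
For a finite cover $\Sigma'=\Gamma'\backslash\bH$ of genus $g$, set $\cX(\Sigma')\coloneqq\cX_{\Gamma'}$.
By Theorem~\ref{thm:construction} this is a connected $d$-Calabi--Yau category, and (ii) and (iii) hold.

We have $\HH_{n-1}(\cT_n)=0$ and $\HH_n(\cT_n)=\bC$.
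The spectral sequence is concentrated in the columns $0\leq p\leq2$, so
\[
\HH^1(\cX_{\Gamma'})\cong\HH_n(\cX_{\Gamma'})\cong H_1(\Gamma',\bC)
\quad\text{and}\quad
\chi(\cX_{\Gamma'})=(2g-2)\,\chi(\cT_n).
\]
This proves (i), with $c_d=2\chi(\cT_{d-1})$.
\hfill\qed

\subsubsection{Proof of Corollary~\ref{cor:main}}
Let $\cY$ be $d$-Calabi--Yau, with a free action of $G$ such that $\cY^G\cong\cX(\Sigma')$.
By \eqref{eq:trace} we have $\HH_*(\cY^G)\cong\HH_*(\cY)^G$, so $q(\cY)\geq2g>0$.
By the Lefschetz formula \cite{Lun}, the supertrace of $h\in G$ on $\HH_*(\cY)$ is the Euler characteristic of $\HH_*(\cY,h)$, which is zero for $h\neq1$.
Hence $\chi(\cY)=|G|\cdot\chi(\cY^G)\neq0$.
Under tensor products of connected Calabi--Yau categories, $\chi$ is multiplicative and $q$ is additive.
So no tensor factor of $\cY$ has $\chi=0$, and in any factorization some factor has $q>0$.
This proves (i).

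Every finite group is a quotient of any surface group of sufficiently large genus.
So (ii) follows from Theorem~\ref{thm:main}(iii).
\hfill\qed

\appendix

\section{Group actions on categories}\label{app:actions}

\paragraph{Outline of section}
We recall the standard formalism of equivariant categories, and prove three lemmas used in \S\ref{sec:construction}.

\subsection{Recollections}

\subsubsection{Equivariant objects}\label{sssec:equivariant}
Let a discrete group $G$ act on $\cC$.
The category $D(\cC)^G$ of equivariant objects is the derived category of the crossed product $\cC\rtimes G$.
It is generated by the compact objects $\Ind X=\bigoplus_{h\in G}hX$ with $X\in\cC$, and $\Hom(\Ind X,\Ind Y)=\bigoplus_h\Hom(X,hY)$.
Induction from a subgroup preserves compact objects, since restriction preserves colimits.
If $G\cong\bZ$, an equivariant object $M$ is the cone of an endomorphism of $\Ind M$.
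So it is compact whenever its underlying object is.

\subsubsection{Equivariant bimodules}\label{sssec:bimodules}
We have $\End(\cC\rtimes G)=\End(\cC)^{G\times G}$.
An object $F\in\End(\cC)^G$, for the conjugation action, defines an endofunctor $F_G$ of $D(\cC)^G$.
As a bimodule, $F_G$ is induced from the diagonal subgroup, so it is compact if $F$ is compact in $\End(\cC)^G$.
If $\cC$ is proper, the linear dual of the diagonal bimodule of $\cC\rtimes G$ is coinduced from $S_\cC$.
The natural map from induction to coinduction therefore gives a map $(S_\cC)_G\to\Id^\vee$.

Let $G'\subset G$ be a normal subgroup and $h_0\in G$, so that $h_0$ acts on $D(\cC)^{G'}$.
The usual formula for the Hochschild homology of a crossed product reads
\begin{equation}\label{eq:trace}
\Tr(h_0F_{G'})\cong C_*\Big(G',\ \bigoplus_{h\in h_0G'}\Tr(hF)\Big),
\end{equation}
where $C_*(G',-)$ denotes group chains and $G'$ acts by conjugation.

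\subsection{Three lemmas}

\begin{lemma}\label{lem:poset}
If $J$ is a partially ordered set with contractible nerve, then $\HH^*(\bC J\otimes\cC)\cong\HH^*(\cC)$ for every category $\cC$.
\end{lemma}

\begin{proof}
The bar resolution of $\bC J$ identifies the left side with the cohomology of the nerve of $J$, with constant coefficients in the Hochschild cochain complex of $\cC$.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $\cC$ be connected.
\begin{enumerate}
\item If $\Gamma$ is a closed hyperbolic surface group, every homomorphism $\Gamma\to\Aut(\cC)$ lifts to an action on $\cC$.
\item Suppose that $\cC\otimes\cC^{\mathrm{op}}$ is also connected.
Then the automorphism space of the pair $(\End(\cC),\Id)$ is discrete and embeds in $\Aut(\cC\otimes\cC^{\mathrm{op}})$.
So the group $\Aut(\cC)$ acts on this pair by conjugation, and any group action on the pair is determined by the isomorphism classes of the acting functors.
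\end{enumerate}
\end{lemma}

\begin{proof}
By To\"en \cite{Toe}, the automorphism space of a category has $\pi_1=(\HH^0)^\times$ and $\pi_i=\HH^{1-i}$ for $i\geq2$.
So the only obstruction in (i) lies in $H^3(\Gamma,\bC^\times)$, which is zero.

In (ii), the automorphism space of the pair is the fiber of the evaluation map at $\Id$, from the automorphism space of $\End(\cC)$ to its space of objects.
The components of the source are of type $K(\bC^\times,1)$, and so is the component of $\Id$ in the target.
Evaluation is an isomorphism on $\pi_1$, since both groups consist of the scalars.
\end{proof}

\begin{lemma}\label{lem:gysin}
Let a closed hyperbolic surface group $\Gamma$ act on $\cC$.
An object $M\in D(\cC)^\Gamma$ is compact if its pullback to $D(\cC)^{\tG}$ is compact.
\end{lemma}

\begin{proof}
Let $e\in H^2(\Gamma,\bC)$ be the Euler class of the central extension $\tG$.
For $W\in D(\cC)^\Gamma$ there is a natural Gysin triangle
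\[
\Hom_\Gamma(M,W)[-2]\xrightarrow{\ e\ }\Hom_\Gamma(M,W)\to\Hom_{\tG}(M,W).
\]
The last term commutes with direct sums in $W$.
So $e$ acts invertibly on the cone of $\bigoplus_i\Hom_\Gamma(M,W_i)\to\Hom_\Gamma(M,\bigoplus_iW_i)$.
Since $e^2\in H^4(\Gamma,\bC)=0$, this cone vanishes.
\end{proof}

\end{document}
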